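\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath, amssymb, enumerate, fullpage}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\SL}{SL}

\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\VV}{\mathbf{V}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Nm}{\mathbf{N}}
\newcommand{\Ql}{\QQ_\ell}
\newcommand{\Zl}{\ZZ_\ell}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\flb}{\bar{\mathfrak{l}}}
\newcommand{\fm}{\mathfrak{m}}
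\newcommand{\Lur}{\Lambda^{\mathrm{ur}}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Non-vanishing of $p$-adic Rankin--Selberg $L$-functions in weight one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
 We show that the $p$-adic Rankin--Selberg $L$-function of a semistable elliptic curve and a weight one theta series is non-zero for a density one set of split primes $p$, under local hypotheses but with no restriction on the analytic rank.
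\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

To a pair of eigenforms $f, g$ of weights $k_1 > k_2$, with $f$ ordinary at $p$, Panchishkin \cite{Pan82} and Hida \cite{Hid88} attach an analytic function $L_p(f, g)$ on the space $\cW$ of characters of $\ZZ_p^\times$. It interpolates the values $L(f, g, \chi, j)$, for $k_2 \le j \le k_1 - 1$ and $\chi$ of $p$-power conductor. Loeffler \cite{Loe18} proved an explicit interpolation formula when $f$ moves in a Coleman family and $g$ in a Hida family. In the applications that motivated his note, the second family consists of theta series of an imaginary quadratic field $K$ in which $p$ splits.

To get arithmetic information out of $L_p(f, g)$, one has to know that it is not the zero function. If $k_1 - k_2 \ge 2$ this is easy, since some of the interpolated values lie outside the open critical strip. If $k_1 - k_2 = 1$, all of them are central values. This case includes the one relevant to the Birch--Swinnerton-Dyer conjecture, where $f$ corresponds to an elliptic curve $E$ and $g$, of weight one, to an Artin representation. The question is then whether a degree four $L$-function has a non-vanishing central twist of $p$-power conductor.

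For degree two the answer is given by Rohrlich's theorem \cite{Roh84}. For degree four, Radziwi\l\l\ and Yang \cite{RY23}, building on work of Luo \cite{Luo05}, have shown that infinitely many Dirichlet twists are non-zero at the centre. Their method exploits a factorisation of the conductor, and so it gives no information about $L_p(f, g)$. Van Order \cite{VO12} has studied the problem for theta series by averaging over ring class characters of $p$-power conductor. There are also congruence methods \cite{FKK12, KN23}, which start from a value already known to be non-zero.

\subsection{Aims of this paper}

We shall prove non-vanishing, for almost all split $p$, when $g$ is a fixed theta series. Let $E/\QQ$ be a semistable elliptic curve of conductor $N$, with newform $f$. Let $K$ have discriminant $-D$, let $\psi$ be a finite-order Hecke character of $K$ of conductor $\ff$, and let $g$ be its theta series. We write $\psi^c$ for the conjugate character, and $\psi\chi$ for $\psi \cdot (\chi \circ \Nm)$. We assume throughout:
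\begin{enumerate}
 \item[(H1)] $N$ is coprime to $D \cdot \Nm\ff$; some odd prime $q \mid N$ is inert in $K$; and $2$ either splits in $K$ or divides $N$.
 \item[(H2)] Only split primes divide $\ff$, and $(\psi/\psi^c)^2 \ne 1$.
\end{enumerate}

\begin{maintheorem}
 For all primes $p$ split in $K$, outside a set of density zero, there is a Dirichlet character $\chi$ of conductor $p$ such that $L(E/K, \psi\chi, 1) \ne 0$. In particular, $L_p(f, g) \ne 0$ for a density one subset of the primes split in $K$.
\end{maintheorem}

A quantitative form is given in Theorem \ref{thm:main}. Corollary \ref{cor:main} deduces an analogue of Rohrlich's theorem on some components of $\cW$, and its consequence for Mordell--Weil groups. We do not assume that $\psi$ is a ring class character, and $L(E/K, \psi, s)$ may vanish to any order at $s = 1$. For example, one may take $N = 35$ and $\psi$ a cubic class group character of $\QQ(\sqrt{-23})$; the root number is then $-1$.

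The proof takes place at an auxiliary prime $\ell$ dividing $p - 1$, with $\chi$ of order $\ell$, and it has two parts.

In \S\ref{sect:selmer} we show that twisting by a character ramified at \emph{one} prime $p$ almost always kills the $\ell$-adic Selmer group, however large it was before. The obstruction to deforming a residual Selmer class is a matrix that depends only on the Frobenius at $p$ in a Heisenberg extension. We prove that this matrix is singular with probability less than $1/(\ell - 1)$. It matters that this bound is independent of the size of the matrix, since the residual Selmer groups are not known to be bounded as $\ell$ varies.

In \S\ref{sect:converse} we prove a converse theorem for the characters $\psi\chi$, which are not self-dual: if three Selmer groups vanish, then the central value is non-zero. Suppose the value is zero. Beilinson--Flach elements transfer this zero to a two-variable $\ell$-adic $L$-function. A theorem of Castella, Liu and Wan \cite{CLW22} then forces that function to vanish along a whole anticyclotomic line. Moving along this line, we reach weights where a theorem from Wan's preprint \cite{Wan19} applies and gives a contradiction. Neither theorem suffices alone, as the first excludes this line and the second excludes our Hodge--Tate weights.

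Several of the ideas have earlier sources. Our matrix is a form of the Mazur--Tate pairing \cite{MT87}, and the relation between such Bockstein maps and Massey products is developed in \cite{LLSWW}. Mazur and Rubin \cite{MR18} kill Selmer groups by twisting at many primes, and we borrow their term ``silent''. Burungale and Tian \cite{BT} obtain non-vanishing from Selmer statistics and a converse theorem. The use of Beilinson--Flach elements to pass between two main conjectures is due to Wan \cite{Wan15}; see also \cite{BSTW}.

One expects $L_p(f, g)$ to be non-zero on every component of $\cW$, for every $p$ and every $g$. We do not prove this. In particular, the method says nothing about the component containing the trivial twist.

\section{Auxiliary primes}
\label{sect:aux}

We identify Hecke characters with Galois characters using arithmetic Frobenius elements. Let $n$ be the order of $\psi$, and put $\rho = \Ind_K^\QQ \psi$. For each prime $\ell$ we fix an isomorphism $\CC \cong \CC_\ell$. If $\ell \equiv 1 \bmod n$, then $\rho$ is defined over $\Zl$, and we set
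\[ T = T_\ell E \otimes \rho, \qquad V = T[1/\ell], \qquad M = T/\ell T, \qquad M^* = \Hom(M, \mu_\ell). \]

\begin{definition}
 A prime $\ell \ge 11$, not dividing $N D \cdot \Nm\ff$ or the class number of $K$, is \emph{good} if:
 \begin{enumerate}[(a)]
  \item $\ell \equiv 1 \bmod n$, and $\ell$ splits in $K$ as $\fl\flb$ with $\psi(\fl) \ne \psi(\flb)$;
  \item the Galois representation on $E[\ell]$ is surjective, and is ramified at each prime dividing $N$;
  \item $a_\ell(a_\ell^n - 1) \not\equiv 0 \bmod \ell$, where $a_\ell = a_\ell(f)$;
  \item $H^0(\QQ_v, M) = H^0(\QQ_v, M^*) = 0$ for all primes $v \mid ND \cdot \Nm\ff$.
 \end{enumerate}
 We let $\fl$ be the prime determined by our isomorphism $\CC \cong \CC_\ell$.
\end{definition}

\begin{lemma}
 \label{lem:good}
 The good primes have positive density.
\end{lemma}

\begin{proof}
 Complex conjugation inverts $\psi/\psi^c$, so by (H2) the extension of $K$ cut out by this character is not abelian over $\QQ$. It is therefore not contained in $K(\mu_n)$, and (a) holds for a set of positive density. A semistable curve has no complex multiplication, so (b) holds for all large $\ell$, by \cite{Ser72} and the theory of the Tate curve.

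 Every element of the image of $\rho$ has order dividing $2n$. So, given (b), a failure of (d) at $v$ implies that $\ell$ divides $\#E(\FF_{v^{2n}})$ if $v \nmid N$, or $v^{2n} - 1$ if $v \mid N$. This excludes finitely many $\ell$.

 The primes with $a_\ell \in \{0, \pm 1\}$ have density zero \cite{Ser81}. Any other prime $\ell \le X$ violating (c) divides $a^n - 1$ for some integer $a$ with $2 \le |a| \le 2\sqrt{X}$. There are $O(\sqrt{X} \log X)$ such primes.
\end{proof}

Let $\ell$ be good. Then $E$ is ordinary at $\ell$, so there is a line $F^+ T_\ell E$, stable under $G_{\Ql}$, with unramified quotient. The restriction of $\rho$ to $G_{\Ql}$ is the sum of the two local components $\psi_\fl$ and $\psi_{\flb}$. We obtain three $G_{\Ql}$-stable direct summands of $T$ of rank two:
\[ T_0^+ = F^+ T_\ell E \otimes \rho, \qquad T_1^+ = T_\ell E \otimes \psi_{\fl}, \qquad T_2^+ = T_\ell E \otimes \psi_{\flb}. \]

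\section{Selmer groups of twists}
\label{sect:selmer}

\subsection{The setting}

In this section we allow $T$ to be more general. Let $\ell$ be an odd prime, $S \ni \ell$ a finite set of primes, and $G_S$ the Galois group of the maximal extension of $\QQ$ unramified outside $S \cup \{\infty\}$. Let $T$ be a finite free $\Zl$-module with a continuous action of $G_S$, and $T^+$ a $G_{\Ql}$-stable direct summand, with quotient $T^-$. We define $V$, $M$ and $M^*$ as before, and let $M^{*,+}$ be the annihilator of $M^+$. The group $\mu_\ell$ will be written additively. We assume:
\begin{enumerate}
 \item[(S1)] $M$ is absolutely irreducible, and some element of $G_S$ acts as $-1$ on $M$ and trivially on $\mu_\ell$.
 \item[(S2)] Every $G_S$-equivariant bilinear map $M \times M \to \mu_\ell$ is alternating.
 \item[(S3)] $H^0(\QQ_v, M) = H^0(\QQ_v, M^*) = 0$ for $v \in S - \{\ell\}$, and neither $M$ nor $M^*$ has the trivial representation of $G_{\Ql}$ as a subquotient.
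 \item[(S4)] The rank of $T^+$ equals the rank of the part of $T$ fixed by complex conjugation.
\end{enumerate}

\begin{lemma}
 \label{lem:axioms}
 Let $\ell$ be good, and let $S$ be the set of primes dividing $\ell N D \cdot \Nm\ff$. Then the three pairs $(T, T_i^+)$ of \S\ref{sect:aux} satisfy \textup{(S1)--(S4)}.
\end{lemma}

\begin{proof}
 The group $\SL_2(\FF_\ell)$ is perfect and $\rho$ has solvable image. Hence the subgroup of $G_S$ acting trivially on $\rho$ and $\mu_\ell$ acts on $E[\ell]$ through all of $\SL_2(\FF_\ell)$. Since $\rho \bmod \ell$ is absolutely irreducible, (S1) follows.

 It also follows that an equivariant pairing on $M$ is the product of the Weil pairing and an invariant bilinear form on $\rho \bmod \ell$. That form has no alternating part, because $\det \rho$ is odd. This proves (S2).

 The Jordan--H\"older factors of $M$ and $M^*$ at $\ell$ are either ramified, or unramified with Frobenius eigenvalue $a_\ell$ times an $n$-th root of unity. So (c) and (d) give (S3). Both ranks in (S4) are $2$.
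\end{proof}

We put
\[ \Sel(M) = \ker\left( H^1(G_S, M) \to H^1(\Ql, M^-) \right), \]
and define $\Sel(M^*)$ in the same way using $M^{*,+}$. By (S3), local duality and the local Euler characteristic formula, $M$ and $M^*$ have no cohomology at the primes of $S - \{\ell\}$. At $\ell$ the two local conditions are orthogonal complements, and the first has dimension $\dim M^+$. So the Greenberg--Wiles formula and (S4) show that $\Sel(M)$ and $\Sel(M^*)$ have the same dimension, which we call $r$.

\begin{definition}
 An element $\sigma \in G_S$ is \emph{silent} if it acts trivially on $\mu_\ell$ and fixes no non-zero vector of $M$. A prime $p \notin S$ is silent if its Frobenius elements are.
\end{definition}

If $p$ is silent, then $p \equiv 1 \bmod \ell$, and $M$ and $M^*$ have no cohomology at $p$. For $\chi$ of conductor $p$ and order $\ell$, we set
\[ \Sel(V \otimes \chi) = \ker\left( H^1(G_{S \cup \{p\}}, V \otimes \chi) \to H^1(\Ql, V^- \otimes \chi) \right). \]
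By the same reasoning as above, this has the same dimension as the corresponding group for the Tate dual of $V \otimes \chi$.

\subsection{The obstruction matrix}

Choose cocycles $x_1, \dots, x_r$ and $y_1, \dots, y_r$ representing bases of $\Sel(M)$ and $\Sel(M^*)$. After adjusting by coboundaries, we may assume that on a fixed decomposition group $G_{\Ql}$ they take values in $M^+$ and $M^{*,+}$ respectively.

The class of $x_i \cup y_j$ in $H^2(G_S, \mu_\ell)$ is locally trivial everywhere. It is therefore zero, since $\ZZ[1/S]$ has trivial class group. So there is a cochain $c_{ij}: G_S \to \mu_\ell$ with $\partial c_{ij} = x_i \cup y_j$, that is,
\begin{equation}
 \label{eq:c}
 c_{ij}(\sigma\tau) = c_{ij}(\sigma) + \sigma c_{ij}(\tau) - \langle x_i(\sigma), \sigma y_j(\tau) \rangle.
\end{equation}

If $v \in S - \{\ell\}$, or $v$ is silent, then on $G_{\QQ_v}$ we have $y_j = \partial m_{j,v}$ for a unique $m_{j,v} \in M^*$. We put $m_{j,\ell} = 0$. In all these cases
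\[ \kappa_{ij,v} = c_{ij} + x_i \cup m_{j,v} \]
is a cocycle on $G_{\QQ_v}$; for $v = \ell$ this holds because $x_i \cup y_j$ vanishes identically there. It thus defines a class in $H^1(\QQ_v, \mu_\ell) = \QQ_v^\times / \QQ_v^{\times \ell}$. By adding to $c_{ij}$ the Kummer cocycle of a suitable $S$-unit, we arrange that
\begin{equation}
 \label{eq:unit}
 \kappa_{ij,v} \text{ is the class of a unit, for every } v \in S.
\end{equation}

\begin{definition}
 For a silent $\sigma \in G_S$, let $B(\sigma)$ be the $r \times r$ matrix over $\mu_\ell \cong \FF_\ell$ with entries
 \[ B(\sigma)_{ij} = c_{ij}(\sigma) + \left\langle x_i(\sigma),\ \sigma(\sigma - 1)^{-1} y_j(\sigma) \right\rangle. \]
 If $r = 0$ we regard it as invertible.
\end{definition}

\begin{proposition}
 \label{prop:obstruction}
 Let $p$ be a silent prime having a Frobenius element $\sigma$ with $B(\sigma)$ invertible. Then $\Sel(V \otimes \chi) = 0$ for every $\chi$ of conductor $p$ and order $\ell$.
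\end{proposition}

\begin{proof}
 Write $\chi = \zeta^{t}$, where $\zeta$ is a primitive $\ell$-th root of unity and $t: G_{S \cup \{p\}} \to \FF_\ell$ is a homomorphism. Put $\cO = \Zl[\zeta]$ and $\varpi = \zeta - 1$. Then $\cO/\varpi^2 = \FF_\ell[\epsilon]$ with $\epsilon^2 = 0$, and $\chi$ reduces to $1 + \epsilon t$.

 Suppose that $\Sel(V \otimes \chi) \ne 0$. By scaling, we find a class in $H^1(G_{S \cup \{p\}}, T \otimes \chi)$ which is not divisible by $\varpi$ and whose image in $H^1(\Ql, T^- \otimes \chi)$ is torsion. That group is torsion-free by (S3), so the image is zero. The reduction of our class modulo $\varpi$ is non-zero. It is unramified at $p$, because $H^1(\QQ_p, M) = 0$, so it lies in $\Sel(M)$. The reduction modulo $\varpi^2$ is therefore represented by a cocycle $x + \epsilon x'$ with
 \[ x = \textstyle\sum_i b_i x_i, \qquad (b_i) \ne 0, \qquad \partial x' = -t \cup x. \]
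 On $G_{\Ql}$, the image of this cocycle in $M^-[\epsilon]$ is the coboundary of some element. This element lies in $\epsilon M^-$, since $H^0(\Ql, M^-) = 0$. So, after changing $x'$ by a coboundary, we may assume that $x'$ takes values in $M^+$ on $G_{\Ql}$.

 Fix $j$, and put $c = \sum_i b_i c_{ij}$ and $\kappa_v = \sum_i b_i \kappa_{ij,v}$. Both $x' \cup y_j$ and $t \cup c$ have coboundary $-t \cup x \cup y_j$, so
 \[ \omega = x' \cup y_j - t \cup c \]
 is a $2$-cocycle on $G_{S \cup \{p\}}$ with values in $\mu_\ell$. At each $v \in S \cup \{p\}$ it is cohomologous to $-t \cup \kappa_v$. For $v = \ell$ this is because $x' \cup y_j$ vanishes on $G_{\Ql}$. For the other $v$ it follows from the identity
 \[ \partial(x' \cup m_{j,v}) = -t \cup x \cup m_{j,v} - x' \cup y_j. \]

 At $v \in S$ the character $t$ is unramified, so $t \cup \kappa_v = 0$ by \eqref{eq:unit}. The local invariants of $\omega$ sum to zero, and $\ell$ is odd, so $t \cup \kappa_p = 0$ as well. Now $\kappa_p$ is unramified, hence the class of a unit. As $t$ is totally and tamely ramified at $p$, it pairs non-trivially with every unit that is not an $\ell$-th power. So the class of $\kappa_p$ is zero. Since $\mu_\ell \subset \QQ_p$, the cocycle $\kappa_p$ is itself zero. We may take the decomposition group at $p$ to be the one giving rise to $\sigma$, and we obtain
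 \[ 0 = \kappa_p(\sigma) = \textstyle\sum_i b_i B(\sigma)_{ij}. \]
 This holds for all $j$, contrary to the invertibility of $B(\sigma)$.
\end{proof}

\subsection{Distribution of the matrix}

Let $G_0 \subset G_S$ be the kernel of the action on $M \oplus \mu_\ell$, and $G_1$ its closed commutator subgroup. The $x_i$ and $y_j$ are homomorphisms on $G_0$, so they vanish on $G_1$. By \eqref{eq:c}, the matrix $C = (c_{ij})$ is a homomorphism on $G_1$, and
\begin{equation}
 \label{eq:shift}
 B(\sigma\tau) = B(\sigma) + C(\tau) \qquad \text{for $\sigma$ silent and $\tau \in G_1$.}
\end{equation}

\begin{lemma}
 \label{lem:symmetric}
 For a suitable choice of the bases $(x_i)$ and $(y_j)$, the group $C(G_1)$ contains all symmetric matrices.
\end{lemma}

\begin{proof}
 Applying \eqref{eq:c} to $\tau\tau' = [\tau, \tau']\tau'\tau$, we find that
 \begin{equation}
  \label{eq:commutator}
  c_{ij}([\tau, \tau']) = \langle x_i(\tau'), y_j(\tau) \rangle - \langle x_i(\tau), y_j(\tau') \rangle \qquad (\tau, \tau' \in G_0).
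 \end{equation}
 By (S1), the group $G_S/G_0$ has a central element acting as $-1$ on $M$ and $M^*$. So its cohomology with these coefficients vanishes, and restriction to $G_0$ is injective on $H^1(G_S, M)$ and $H^1(G_S, M^*)$.

 Suppose first that $M \not\cong M^*$. The image of $G_0$ in $M^r \oplus (M^*)^r$ under $(x_i, y_j)$ is a $G_S$-submodule. If it were proper, then Schur's lemma would give a linear relation on $G_0$ among the $x_i$ or among the $y_j$. So it is the whole module, and the commutators \eqref{eq:commutator} generate all matrices.

 Now suppose that $M \cong M^*$, and identify the two. By (S2) the resulting pairing on $M$ is alternating. Let $U$ be the sum of $\Sel(M)$ and $\Sel(M^*)$ in $H^1(G_S, M)$. The same argument shows that $G_0$ surjects onto $\Hom(U, M)$. Take $\tau$ and $\tau'$ mapping to $\alpha \otimes m$ and $\beta \otimes m'$, where $\alpha, \beta$ are linear forms on $U$. Then \eqref{eq:commutator} becomes
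 \[ -\langle m, m' \rangle \left( \alpha(x_i)\beta(y_j) + \beta(x_i)\alpha(y_j) \right). \]
 Hence $C(G_1)$ contains the matrix $(b(x_i, y_j))$ for every symmetric bilinear form $b$ on $U$. Choose the two bases so that they begin with a common basis of $\Sel(M) \cap \Sel(M^*)$. There is then a linear map $U \to \FF_\ell^r$ taking both $x_i$ and $y_i$ to the $i$-th basis vector. Pulling back symmetric forms along this map gives every symmetric matrix.
\end{proof}

\begin{theorem}
 \label{thm:selmer}
 Assume \textup{(S1)--(S4)}. Let $F$ be an abelian number field containing $\mu_\ell$ and unramified at the primes outside $S$. Consider the silent primes $p$, totally split in $F$, such that $\Sel(V \otimes \chi) \ne 0$ for some $\chi$ of conductor $p$ and order $\ell$. Their upper density, relative to all primes totally split in $F$, is at most $1/(\ell - 1)$.
\end{theorem}

\begin{proof}
 Fix an $r \times r$ matrix $A$ over $\FF_\ell$, and let $Z$ be a uniformly random symmetric matrix. For each non-zero vector $w$, the vector $Zw$ is uniformly distributed, so $(A + Z)w = 0$ with probability $\ell^{-r}$. Summing over the $(\ell^r - 1)/(\ell - 1)$ lines, we see that $A + Z$ is singular with probability less than $1/(\ell - 1)$.

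 Let $H \subset G_S$ be the subgroup fixing $F$. It contains $G_1$, and its silent elements form a union of cosets of $G_1$. By \eqref{eq:shift} and Lemma \ref{lem:symmetric}, the matrix $B$ is singular on a proportion less than $1/(\ell - 1)$ of each such coset. So the silent $\sigma \in H$ with $B(\sigma)$ singular form an open and closed set of relative measure less than $1/(\ell - 1)$. By Proposition \ref{prop:obstruction}, this set contains the entire Frobenius class of each prime in the statement. We conclude by the Chebotarev density theorem.
\end{proof}

\section{Two-variable $\ell$-adic $L$-functions}
\label{sect:Lfunctions}

\subsection{A family of theta series}

We return to the situation of \S\ref{sect:aux}. For this section and the next we fix a good prime $\ell$, a silent prime $p$ split in $K$, and a character $\chi$ of conductor $p$ and order $\ell$. We put $\eta = \psi\chi$ and $V_\eta = V \otimes \chi$. We write $\Sel_i(V_\eta)$ for the Selmer group defined by $T_i^+$.

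Let $\Gamma$ be the Galois group of the $\Zl^2$-extension of $K$, and $\Gamma^+ \cong \Zl$ the subgroup fixed by complex conjugation. Put $\Lambda = \cO[[\Gamma]]$, where $\cO = \Zl[\mu_\ell]$. Let $\Lur$ be the same ring formed over the completed maximal unramified extension of $\cO$. In either ring, $\fm$ denotes the augmentation ideal, a prime of height two. We let $\fa \subset \fm$ be the height one prime generated by the augmentation ideal of $\Gamma^+$; it cuts out the anticyclotomic characters.

For $a, b \in (\ell - 1)\ZZ$ there is a unique Hecke character $\tau_{a,b}$ of conductor $1$ that sends a principal ideal $(x)$ to $x^a \bar{x}^b$ and whose $\ell$-adic avatar factors through $\Gamma$. Here we use that $\ell$ does not divide the class number. Below, $a$ and $j$ always denote multiples of $\ell - 1$. For $F \in \Frac \Lur$, we write $F(a, j)$ for the value of $F$ at $\tau_{a,0}\Nm^{-j} = \tau_{a-j,-j}$. Thus $\fm$ is the point $(0, 0)$, and the points $(2j, j)$ lie on $\fa$.

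For $a \ge 0$, let $g_a$ be the theta series of $\phi_a = \eta\tau_{a,0}$. It is a newform of weight $a + 1$ and level $N' = D p^2 \cdot \Nm\ff$, which is coprime to $N$. The $\ell$-stabilisations of the $g_a$ with eigenvalue $\phi_a(\flb)$ form a Hida family $\cG$. Its weight variable and the cyclotomic variable are coordinates on $\Lambda$.

Hida's construction gives two elements $L_f$ and $L_\cG$ of $\Frac \Lambda$. Both interpolate the values
\[ L(f, g_a, 1 + j) = L(E/K, \phi_a, 1 + j), \]
the first where $f$ has the larger weight, and the second where $g_a$ does. The function $L_f$ is regular at $\fm$, and $L_f(0, 0)$ is a multiple of $L(E/K, \eta, 1)$; see \cite[Theorem 6.3 and Proposition 2.10]{Loe18}.

\subsection{Results from Eisenstein congruences}

Let $w \in \{\fl, \flb\}$. For a discrete $G_K$-module $A$, let $\Sel_w(A) \subset H^1(K, A)$ consist of the classes unramified at all primes other than $w$. We write $X_w^{\pm}$ for the Pontryagin dual of $\Sel_w(A^\pm)$, where
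\[ A^\pm = T_\ell E \otimes \Lambda^\vee\left( (\eta\tau^{\mathrm{univ}})^{\pm 1} \right) \]
and $\tau^{\mathrm{univ}}: \Gamma \to \Lambda^\times$ is the tautological character. These are four finitely generated $\Lambda$-modules. Each of the two theorems below involves one particular sign and one particular $w$. We shall treat all four cases together, so there is no need to record which.

We write $u(a, j) \doteq u'(a, j)$ if there are constants $C_0, C_1, C_2 \in \CC_\ell^\times$ such that $u(a, j) = C_0 C_1^a C_2^j\, u'(a, j)$ throughout the range considered. With $\alpha, \beta$ the roots of $X^2 - a_\ell X + \ell$, we put
\[ \cE(a, j) = \prod_{\gamma \in \{\alpha, \beta\}} \left( 1 - \frac{\ell^j}{\gamma\, \phi_a(\flb)} \right) \left( 1 - \frac{\gamma\, \phi_a(\fl)}{\ell^{1 + j}} \right). \]
This is never zero, because $\gamma\phi_a(\fl)$ and $\gamma\phi_a(\flb)$ have complex absolute value $\ell^{(a+1)/2}$ and $a$ is even.

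\begin{theorem}[Castella--Liu--Wan]
 \label{thm:CLW}
 There is an element $\cL \in \Frac \Lur$ such that
 \[ \cL(a, j) \doteq j!\,(j - 1)!\, \cE(a, j)\, L(E/K, \phi_a, 1 + j) \qquad \text{for } a/2 \le j \le a - 1. \]
 Moreover, for one of the modules $X = X_w^\pm$, we have
 \[ \ord_P \cL \le \operatorname{length}\, (X \otimes_\Lambda \Lur)_P \]
 for every height one prime $P$ of $\Lur$ having zero intersection with the Iwasawa algebra of $\Gamma^+$.
\end{theorem}

The first statement is the interpolation formula in the introduction of \cite{CLW22}, at characters unramified at $\ell$ with $(k_1, k_2) = (1 + j - a, 1 + j)$. The second is \cite[Theorem 8.2.1(1)]{CLW22}. We have translated the variable, so that the character $\xi$ of that paper is $\eta$ times a Teichm\"uller character. Its hypotheses hold in our situation: $f$ has weight two, trivial character and squarefree level prime to $\ell$; the level satisfies (H1); $\ell$ and all the primes at which $\xi$ ramifies are split in $K$; and $E[\ell]$ is irreducible over $K$.

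\begin{theorem}[Wan]
 \label{thm:Wan}
 Suppose that $\chi(q) \ne 1$, and let $\phi = \eta\tau_{j,-j}$ with $j > 0$. If $L(E/K, \phi, 1) = 0$, then one of the groups $\Sel_w(E[\ell^\infty] \otimes \phi^{\pm 1})$ is infinite.
\end{theorem}

\begin{proof}
 This is a case of \cite[Theorem 1.3]{Wan19}. That theorem concerns a cuspidal representation of a unitary group, unramified and ordinary at a split prime $\ell$, twisted by a Hecke character. It states that the Selmer group has positive corank if the central value vanishes, under three assumptions:
 \begin{itemize}
  \item the residual representation of $G_K$ is absolutely irreducible;
  \item $0$ and $1$ are not Hodge--Tate weights;
  \item the group is quasi-split at every prime where the local $L$-factor has a pole at $-\tfrac12$.
 \end{itemize}

 We transfer $f$ to the definite quaternion algebra ramified at $q$, and from there to the associated unitary group for $K/\QQ$. This group has signature $(2, 0)$, so the Selmer group in question has no condition at one prime above $\ell$ and the strict condition at the other. It is therefore contained in one of our four groups.

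 The first assumption holds as $\ell$ is good, and the second as $j \ge \ell - 1 \ge 10$. The group is quasi-split at every prime except $q$. In the unitary normalisation, the local factor at $q$ is $(1 - \phi(q)^{\pm 1} q^{-2s-1})^{-1}$. Here $\phi(q) = \psi(q)\chi(q)^2$ is a root of unity of order divisible by $\ell$, so this factor has no real pole.
\end{proof}

The following comparison is well known in similar settings. We prove it in the appendix, in the form we need.

\begin{proposition}
 \label{prop:compare}
 The functions $\cL$ and $L_\cG$ are non-zero, and $\cL / L_\cG \in \Lur[1/\ell]$.
\end{proposition}

\section{A converse theorem}
\label{sect:converse}

Let $R$ be the localisation of $\Lambda$ at $\fm$. Its residue field has characteristic zero.

\begin{proposition}
 \label{prop:transfer}
 If $\Sel_0(V_\eta) = 0$ and $L(E/K, \eta, 1) = 0$, then $L_\cG \in \fm R$.
\end{proposition}

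\begin{proof}
 The ratio $\eta(\fl)/\eta(\flb) = \psi(\fl)/\psi(\flb)$ is a non-trivial root of unity of order prime to $\ell$. So $\cG$ is residually irreducible and $\ell$-distinguished, and its weight one member is regular at $\ell$. By \cite[Theorem 1.1]{BD16}, the eigencurve is smooth at this member. In particular no other branch passes through it, and the congruence ideal of $\cG$ becomes trivial over $R$.

 Let $\VV$ be the free $R$-module of rank four obtained from $V_\ell E$, the dual of the Galois representation of $\cG$, and the cyclotomic deformation, as in \cite[\S 8]{KLZ17}. We have $\VV/\fm\VV = V_\eta$. The ordinary filtrations of $E$ and $\cG$ give rank one subquotients $\VV^{\pm\pm}$ for $G_{\Ql}$, where the first sign refers to $E$. By (S3), all their local cohomology is in degree one. So each $H^1(\Ql, \VV^{\pm\pm})$ is free of rank one over $R$, with reduction $H^1(\Ql, V_\eta^{\pm\pm})$, and $H^1(\Ql, -)$ is exact on the filtration steps.

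 Let $z \in H^1(G_{S \cup \{p\}}, \VV)$ be the Beilinson--Flach class. Its image in $H^1(\Ql, \VV^{--})$ is zero \cite[Proposition 8.1.7]{KLZ17}. It therefore determines classes $z^{-+} \in H^1(\Ql, \VV^{-+})$ and $z^{+-} \in H^1(\Ql, \VV^{+-})$. We apply the explicit reciprocity law \cite[Theorem 10.2.2]{KLZ17}, with the two families in either order. This gives $R$-linear maps
 \[ \lambda_f: H^1(\Ql, \VV^{-+}) \to R, \qquad \lambda_\cG: H^1(\Ql, \VV^{+-}) \to R \]
 such that $\lambda_f(z^{-+}) = L_f$ and $\lambda_\cG(z^{+-}) = L_\cG$ up to units. The second map is $R$-valued because the congruence ideal is trivial. The smoothing factor in the reciprocity law is a unit, since its value at $\fm$ has the form $c^2 - \zeta c$ for an integer $c > 1$ and a root of unity $\zeta$.

 The map $\lambda_f$ is an isomorphism. Indeed, it is the Perrin-Riou regulator composed with the two Eichler--Shimura maps of \cite[Proposition 10.1.1]{KLZ17}, both of which are isomorphisms here. The character $V_\eta^{-+}$ is unramified, with Frobenius eigenvalue of complex absolute value $\ell^{1/2}$. So the regulator reduces modulo $\fm$ to a non-zero multiple of the dual exponential map, which is bijective.

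 Our assumption on the $L$-value gives $L_f \in \fm R$, so $z^{-+}$ vanishes modulo $\fm$. The reduction of $z$ then lies in $\Sel_0(V_\eta)$, which is zero. Hence $z^{+-}$ also vanishes modulo $\fm$, and $L_\cG \in \fm R$.
\end{proof}

\begin{lemma}
 \label{lem:control}
 Suppose that $\Sel_1(V_\eta) = \Sel_2(V_\eta) = 0$. Then all four modules $X_w^\pm$ vanish after localising at $\fm$. Moreover, for all but finitely many $j$, the four groups $\Sel_w(E[\ell^\infty] \otimes (\eta\tau_{j,-j})^{\pm 1})$ are finite.
\end{lemma}

\begin{proof}
 Write $A = A^\pm$ and $W = A[\fm] = E[\ell^\infty] \otimes \eta^{\pm 1}$. Let $v$ be a prime of $K$ above $S \cup \{p\}$. The residual representation has no $G_{K_v}$-invariants, by (S3) and the silence of $p$, so neither does $A$. Since $\fm$ is generated by a regular sequence, it follows that $H^1(W) = H^1(A)[\fm]$, both locally at $v$ and for the Galois group of $K$ with ramification restricted to $S \cup \{p\}$.

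 Also, $\mathrm{Frob}_v - 1$ is injective on the Artinian module $A^{I_v}$, hence bijective. So an unramified class in $H^1(K_v, A)$ is trivial. Thus $\Sel_w(A)[\fm]$ is the group of classes for $W$ that are unramified outside $S \cup \{p\}$ and trivial at each such $v \ne w$.

 By Shapiro's lemma, the corank of this group is the dimension of $\Sel_1(V_\eta)$, of $\Sel_2(V_\eta)$, or of one of their counterparts for the Tate dual. So it is finite, and Nakayama's lemma gives the first assertion.

 It follows that $X_w^\pm$ is killed by some $h \in \Lambda$ with $h \notin \fm$. As $h$ is non-zero modulo $\fa$, we have $h(2j, j) \ne 0$ for all but finitely many $j$. The group $\Sel_w(E[\ell^\infty] \otimes (\eta\tau_{j,-j})^{\pm 1})$ is cofinitely generated and injects into $\Sel_w(A)$, so it is killed by $h(2j, j)$. This gives the second assertion.
\end{proof}

\begin{theorem}
 \label{thm:converse}
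 If $\chi(q) \ne 1$ and $\Sel_i(V_\eta) = 0$ for $i = 0, 1, 2$, then $L(E/K, \psi\chi, 1) \ne 0$.
\end{theorem}

\begin{proof}
 Suppose the value is zero. By Propositions \ref{prop:compare} and \ref{prop:transfer}, $\cL$ is a non-zero element of the maximal ideal of the local ring $\Lur_\fm$. So there is a height one prime $P \subset \fm$ of $\Lur$ with $\ord_P \cL > 0$.

 By Lemma \ref{lem:control}, all the modules $X_w^\pm$ vanish at $P$. Theorem \ref{thm:CLW} therefore shows that $P$ meets the Iwasawa algebra of $\Gamma^+$ in a non-zero prime. That prime is contained in the augmentation ideal, so equals it, and $P = \fa$.

 Thus $\cL(2j, j) = 0$ for all but finitely many $j$. For $j > 0$ these points are in the range of interpolation, and $\cE(2j, j) \ne 0$. Hence $L(E/K, \eta\tau_{j,-j}, 1) = 0$ for all large $j$. Theorem \ref{thm:Wan} now contradicts the second assertion of Lemma \ref{lem:control}.
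\end{proof}

\section{Non-vanishing}

We can now prove the result announced in the introduction.

\begin{theorem}
 \label{thm:main}
 Assume \textup{(H1)} and \textup{(H2)}.
 \begin{enumerate}[(i)]
  \item Let $\ell$ be good. Among the primes $p \equiv 1 \bmod \ell$ that split in $K$, all those outside a set of upper relative density at most $6/(\ell - 1)$ satisfy
  \[ L(E/K, \psi\chi, 1) \ne 0 \quad \text{for every $\chi$ of conductor $p$ and order $\ell$.} \]
  \item Let $m \ge 1$. For all primes $p$ split in $K$, outside a set of density zero, there are at least $m$ characters $\chi$ of conductor $p$ with $L(E/K, \psi\chi, 1) \ne 0$.
 \end{enumerate}
\end{theorem}

\begin{proof}
 (i) These are the primes totally split in $F = K(\mu_\ell)$. By Theorem \ref{thm:converse}, a prime $p \notin S$ can be an exception only for one of the following three reasons.
 \begin{itemize}
  \item It is not silent. Given the values of $\psi$ at the two primes above $p$, the Frobenius on $E[\ell]$ is equidistributed in $\SL_2(\FF_\ell)$. A fixed vector in $M$ forces its trace to take one of at most two values. At most $\ell^2 + \ell$ elements of $\SL_2(\FF_\ell)$ have a given trace, so the relative density is at most $2/(\ell - 1)$.
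  \item The prime $q$ is an $\ell$-th power modulo $p$. Then $p$ splits completely in $F(q^{1/\ell})$, which happens with relative density $1/\ell$.
  \item It is silent, but $\Sel_i(V \otimes \chi) \ne 0$ for some $i$ and $\chi$. By Lemma \ref{lem:axioms} and Theorem \ref{thm:selmer}, the upper relative density is at most $3/(\ell - 1)$.
 \end{itemize}
 Adding these bounds proves (i).

 (ii) Let $Y > m$, and let $\Sigma$ be a finite set of good primes larger than $Y$. The primes split in $K$ and not congruent to $1$ modulo any $\ell \in \Sigma$ have density $\tfrac12 \prod_{\ell \in \Sigma} (1 - \tfrac{1}{\ell - 1})$. The exceptions in (i) for a given $\ell$ have upper density at most $3/(\ell - 1)^2$. Every other split prime has at least $\ell - 1 \ge m$ non-vanishing twists, for some $\ell \in \Sigma$. So the exceptions to (ii) have upper density at most
 \[ \frac12 \prod_{\ell \in \Sigma} \left( 1 - \frac{1}{\ell - 1} \right) + \sum_{\ell > Y} \frac{3}{(\ell - 1)^2}. \]
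 By Lemma \ref{lem:good}, the sum of $1/\ell$ over good primes diverges, so the product tends to zero as $\Sigma$ grows. We then let $Y \to \infty$.
\end{proof}

\begin{corollary}
 \label{cor:main}
 For all primes $p$ split in $K$, outside a set of density zero, $E$ is ordinary at $p$ and there is a character $\chi$ of conductor $p$ with the following properties.
 \begin{enumerate}[(i)]
  \item The function $L_p(f, g)$ is not identically zero on the component of $\cW$ containing $x \mapsto x\chi^{-1}(x)$.
  \item For all but finitely many characters $\nu$ whose order and conductor are powers of $p$, we have $L(E/K, \psi\chi\nu, 1) \ne 0$.
  \item For all but finitely many such $\nu$, the representation $\rho \otimes \chi\nu$ does not occur in $E(\overline{\QQ}) \otimes \CC$.
 \end{enumerate}
\end{corollary}

\begin{proof}
 The ordinary primes have density one. Take such a prime $p \nmid ND \cdot \Nm\ff$, and $\chi$ as in Theorem \ref{thm:main}(ii). By \cite[Theorem 6.3 and Proposition 2.10]{Loe18}, the value of $L_p(f, g)$ at $x \mapsto x (\chi\nu)^{-1}(x)$ is a non-zero multiple of $L(E/K, \psi\chi\nu, 1)$. The case $\nu = 1$ gives (i). Since $f$ is ordinary, $L_p(f, g)$ is a bounded function with coefficients in a finite extension of $\QQ_p$. It therefore has finitely many zeros on this component, which gives (ii). Finally, $\rho \otimes \chi\nu$ is odd and irreducible, with conductor prime to $N$, so (iii) follows from (ii) and \cite[Theorem A]{BDR15}.
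\end{proof}

\begin{remark}
 Theorem \ref{thm:selmer} makes no use of $g$ being a theta series. What is lacking for other pairs of weights $(k, k - 1)$ is a counterpart of Theorem \ref{thm:converse}.
\end{remark}

\appendix

\section{Comparison of the interpolation formulae}

We prove Proposition \ref{prop:compare}, keeping the notation of \S\ref{sect:Lfunctions}. Put $\nu_a = \phi_a / \phi_a^c$ and
\[ e(a) = \left( 1 - \nu_a(\fl) \right) \left( 1 - \ell^{-1}\nu_a(\fl) \right). \]

\subsubsection*{Step 1}

The levels of $f$ and $g_a$ are coprime, so their primitive and imprimitive Rankin--Selberg $L$-functions agree. For $1 \le j \le a - 1$, the formula of \cite[Proposition 2.10]{Loe18} then reads
\[ L_\cG(a, j) \doteq \frac{j!\,(j - 1)!\, \cE(a, j)}{e(a)\, \langle g_a, g_a \rangle}\, L(E/K, \phi_a, 1 + j). \]
For $j > (a + 1)/2$ the Euler product converges absolutely. Hence both $L_\cG$ and $\cL$ are non-zero.

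\subsubsection*{Step 2}

Consider the series $\sum_m |a_m(g_a)|^2 m^{-s-a}$. At a prime $v \mid N'$ its Euler factor is $1$ or $(1 - v^{-s})^{-1}$, independently of $a$. At the other primes its Euler factors are those of $\zeta_K(s) L(\nu_a, s)/\zeta(2s)$. Rankin's formula for the residue at $s = 1$ therefore gives
\[ \langle g_a, g_a \rangle \doteq a!\, L^{(N')}(\nu_a, 1) = a!\, L^{(N')}(\nu_a^{-1}, 1), \]
where the superscript indicates that the factors at primes dividing $N'$ are omitted.

For $a > 0$, the character $\nu_a\Nm$ has infinity type $(a + 1, 1 - a)$. It is in the interpolation range of Katz's measure on the ray class group modulo $N'\ell^\infty$. By \cite[Theorem II.4.14]{dS87}, its integral is $\doteq e(a)\, a!\, L^{(N')}(\nu_a^{-1}, 1)$. So integrating $\Nm \cdot \eta\tau/(\eta\tau)^c$, as a function of the character $\tau$ of $\Gamma$, defines a non-zero $\cK \in \Lur$ with
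\[ \cK(a, j) \doteq e(a)\, \langle g_a, g_a \rangle. \]

\subsubsection*{Step 3}

Let $Q = \cL/(\cK L_\cG)$. By the first two steps and Theorem \ref{thm:CLW}, we have $Q(a, j) = C_0 C_1^a C_2^j$ at all points of the cone $a/2 \le j \le a - 1$, outside the zero locus of some non-zero element of $\Lur$. This cone is Zariski-dense and closed under addition. So translation by any point of the cone multiplies $Q$ by a constant.

The divisor of $Q$ on $\Lur[1/\ell]$ is therefore invariant under the lattice $(\ell - 1)\ZZ^2$. It has finitely many components, so each is invariant under a sublattice of finite index. But every orbit of such a sublattice is Zariski-dense, so the divisor is zero. Thus $Q$ is a unit of $\Lur[1/\ell]$, and $\cL/L_\cG = Q\cK$ lies in that ring. \qed

\begin{thebibliography}{LLSWW23}

\bibitem[BD16]{BD16}
J.~Bella\"iche and M.~Dimitrov, \emph{On the eigencurve at classical weight 1 points}, Duke Math. J. \textbf{165} (2016), 245--266.

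\bibitem[BDR15]{BDR15}
M.~Bertolini, H.~Darmon, and V.~Rotger, \emph{Beilinson--Flach elements and Euler systems II: the Birch and Swinnerton-Dyer conjecture for Hasse--Weil--Artin $L$-functions}, J. Algebraic Geom. \textbf{24} (2015), 569--604.

\bibitem[BSTW24]{BSTW}
A.~Burungale, C.~Skinner, Y.~Tian, and X.~Wan, \emph{Zeta elements for elliptic curves and applications}, preprint, 2024, arXiv:2409.01350.

\bibitem[BT26]{BT}
A.~Burungale and Y.~Tian, \emph{A rank zero $p$-converse to a theorem of Gross--Zagier, Kolyvagin and Rubin}, Ann. of Math. (2026).

\bibitem[CLW22]{CLW22}
F.~Castella, Z.~Liu, and X.~Wan, \emph{Iwasawa--Greenberg main conjecture for non-ordinary modular forms and Eisenstein congruences on $\mathrm{GU}(3,1)$}, Forum Math. Sigma \textbf{10} (2022), arXiv:2109.08375.

\bibitem[dS87]{dS87}
E.~de~Shalit, \emph{Iwasawa theory of elliptic curves with complex multiplication}, Perspectives in Mathematics, vol.~3, Academic Press, 1987.

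\bibitem[FKK12]{FKK12}
J.~Fearnley, H.~Kisilevsky, and M.~Kuwata, \emph{Vanishing and non-vanishing Dirichlet twists of $L$-functions of elliptic curves}, J. London Math. Soc. \textbf{86} (2012), 539--557.

\bibitem[Hid88]{Hid88}
H.~Hida, \emph{A $p$-adic measure attached to the zeta functions associated with two elliptic modular forms. II}, Ann. Inst. Fourier \textbf{38} (1988), no.~3, 1--83.

\bibitem[KLZ17]{KLZ17}
G.~Kings, D.~Loeffler, and S.~L. Zerbes, \emph{Rankin--Eisenstein classes and explicit reciprocity laws}, Cambridge J. Math. \textbf{5} (2017), 1--122.

\bibitem[KN23]{KN23}
D.~Kriz and A.~C. Nordentoft, \emph{Horizontal $p$-adic $L$-functions}, preprint, 2023, arXiv:2310.20678.

\bibitem[LLSWW23]{LLSWW}
Y.~H.~J. Lam, Y.~Liu, R.~Sharifi, P.~Wake, and J.~Wang, \emph{Generalized Bockstein maps and Massey products}, Forum Math. Sigma \textbf{11} (2023).

\bibitem[Loe18]{Loe18}
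D.~Loeffler, \emph{A note on $p$-adic Rankin--Selberg $L$-functions}, Canad. Math. Bull. \textbf{61} (2018), 608--621, arXiv:1704.04049.

\bibitem[Luo05]{Luo05}
W.~Luo, \emph{Nonvanishing of $L$-functions for $\mathrm{GL}(n, \mathbf{A}_\QQ)$}, Duke Math. J. \textbf{128} (2005), 199--207.

\bibitem[MR18]{MR18}
B.~Mazur and K.~Rubin, \emph{Diophantine stability}, with an appendix by M.~Larsen, Amer. J. Math. \textbf{140} (2018), 571--616.

\bibitem[MT87]{MT87}
B.~Mazur and J.~Tate, \emph{Refined conjectures of the ``Birch and Swinnerton-Dyer type''}, Duke Math. J. \textbf{54} (1987), 711--750.

\bibitem[Pan82]{Pan82}
A.~Panchishkin, \emph{Le prolongement $p$-adique analytique des fonctions $L$ de Rankin. I}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{295} (1982), 51--53.

\bibitem[RY23]{RY23}
M.~Radziwi\l\l\ and L.~Yang, \emph{Non-vanishing of twists of $\mathrm{GL}_4(\mathbf{A}_\QQ)$ $L$-functions}, 2023, arXiv:2304.09171.

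\bibitem[Roh84]{Roh84}
D.~Rohrlich, \emph{On $L$-functions of elliptic curves and cyclotomic towers}, Invent. Math. \textbf{75} (1984), 409--423.

\bibitem[Ser72]{Ser72}
J.-P. Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. \textbf{15} (1972), 259--331.

\bibitem[Ser81]{Ser81}
J.-P. Serre, \emph{Quelques applications du th\'eor\`eme de densit\'e de Chebotarev}, Publ. Math. IH\'ES \textbf{54} (1981), 123--201.

\bibitem[VO12]{VO12}
J.~Van~Order, \emph{Rankin--Selberg $L$-functions in cyclotomic towers, I and II}, preprints, 2012, arXiv:1207.1672 and arXiv:1207.1673.

\bibitem[Wan15]{Wan15}
X.~Wan, \emph{Iwasawa main conjecture for supersingular elliptic curves}, preprint, 2015, arXiv:1411.6352.

\bibitem[Wan19]{Wan19}
X.~Wan, \emph{Iwasawa theory for $\mathrm{U}(r,s)$, Bloch--Kato conjecture and functional equation}, preprint, 2019, arXiv:1908.07205.

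\end{thebibliography}
\end{document}
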